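\documentclass[11pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{C}[Th]{Corollary}
\newtheorem{Proposition}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{R}[Th]{Remark}
\newtheorem{E}[Th]{Example}
\theoremstyle{plain}
\newtheorem*{TeoA}{Theorem A}
\newtheorem*{TeoB}{Theorem B}
\newtheorem*{TeoC}{Theorem C}
\numberwithin{equation}{section}

\title{Bernstein Type Inequalities and Mityagin's Extension Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1961 Mityagin asked for a geometric description of the compact sets $K\subset\mathbb R^N$ from which $C^\infty$ Whitney jets can be extended by a continuous linear operator. We give such a description for all $N$ in terms of small holomorphic disks with most of their boundary near $K$. For $N=1$ it becomes a Wiener type test involving only the distances between points of $K$. We also find the exact range of growth of Markov factors in which they do not decide the existence of the operator.
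\end{abstract}

\maketitle

\section{Formulation of Main Results}
\subsection{}
Let $K\subset\mathbb R^N$ be a nonempty compact set. By $\mathcal E(K)$ we denote the Fr\'echet space of {\em Whitney jets} on $K$, i.e. of families $f=(f^\alpha)_{\alpha\in\mathbb Z_+^N}$ of the form $f^\alpha=D^\alpha G|_K$ with $G\in C^\infty(\mathbb R^N)$. The set $K$ has the {\em extension property} if the restriction map $C^\infty(\mathbb R^N)\rightarrow\mathcal E(K)$ has a continuous linear right inverse. Mityagin \cite{Mi} showed that a segment has this property and a point does not. He posed the problem of characterizing it geometrically; see \cite{GU} for the history.

The property holds for closures of Lipschitz domains \cite{St}, for fat subanalytic sets \cite{Bi}, for sets with polynomial cusps \cite{PP} and, more generally, for sets admitting Markov's inequality \cite{Pl}. By a recent theorem of Bia{\l}as-Cie\.z and Pierzcha{\l}a \cite{BP}, the last class consists exactly of the sets with H\"older continuous Green function. Markov's inequality is not necessary, however, see \cite{G1}. Tidten \cite{T1} proved that the extension property is equivalent to the linear topological property (DN) of $\mathcal E(K)$, and Frerick \cite{F} reformulated this in terms of interpolation inequalities. Operators with a linear loss of derivatives, or with no loss, are characterized by local Markov inequalities \cite{FJW1, FJW2}. On the line there are a sufficient and a different necessary metric condition \cite{T2}, and criteria for special families of Cantor sets \cite{G2, GU}. According to \cite{GU}, neither Hausdorff measures nor the growth of Markov factors can characterize the property. To our knowledge, no geometric condition that is both necessary and sufficient was known, even for $N=1$.

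In this paper we give such a condition. The approach has parallels with Brudnyi's work \cite{Br} on Bernstein type inequalities on graphs of holomorphic maps, which does not consider extension operators. There a whole family of polynomial inequalities is encoded in a normalized plurisubharmonic envelope, and the question becomes whether the envelope is bounded or vanishes, see \cite[Th.\,1.2]{Br}. The inequalities themselves are proved at a radius adapted to the polynomial and then carried to other radii. We work with radii $\delta$ that shrink to zero and are adapted to a jet, normalizing by $\ln\frac1\delta$ rather than by a function of the degree. To return from plurisubharmonic functions to holomorphic ones we use the Ohsawa--Takegoshi theorem, as in Demailly's regularization \cite{D}. Testing (DN) on cut-off functions is a standard device, cf. \cite{T1, F}.

\subsection{}
In this part we state the criterion in all dimensions.

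We regard $K$ as a subset of $\mathbb C^N$. By $\mathbb B_r(x)\subset\mathbb C^N$ we denote the open Euclidean ball of radius $r$ centered at $x$, by $\mathbb D\subset\mathbb C$ the open unit disk, and we set $K_\delta:=\bigcup_{x\in K}\mathbb B_\delta(x)$. Let $x\in K$, $0<\delta\le\frac14$ and $\sqrt\delta<\rho\le1$. A plurisubharmonic function $u$ on $\mathbb B_\rho(x)$ is called {\em admissible} if $u\le1$ everywhere and $u\le0$ on $K_\delta\cap\mathbb B_\rho(x)$. We define
\[
\omega_K(x,\delta,\rho):=\sup\bigl\{u(a)\,:\,u\ \text{is admissible},\ a\in\mathbb B_{\sqrt\delta}(x)\bigr\},\qquad
\omega_K(\delta,\rho):=\sup_{x\in K}\omega_K(x,\delta,\rho).
\]
These numbers lie in $[0,1]$ and do not increase with $\rho$. They are exponents in a Bernstein type inequality. Namely, let $F$ be holomorphic on $\mathbb B_\rho(x)$, with $|F|\le A_2$ there and $|F|\le A_1$ on $K_\delta\cap\mathbb B_\rho(x)$, where $0<A_1\le A_2$. Then
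\begin{equation}\label{bern}
\sup_{\mathbb B_{\sqrt\delta}(x)}|F|\le A_1\left(\frac{A_2}{A_1}\right)^{\omega_K(\delta,\rho)}.
\end{equation}
(If $A_1<A_2$, apply the definition to $u=\ln(|F|/A_1)/\ln(A_2/A_1)$.)

\begin{Th}\label{main}
For a compact set $K\subset\mathbb R^N$ the following conditions are equivalent.
\begin{itemize}
\item[(a)] $K$ has the extension property.\smallskip
\item[(b)] $\displaystyle\lim_{\eta\rightarrow0}\,\varlimsup_{\delta\rightarrow0}\,\omega_K(\delta,\delta^\eta)=0$.\smallskip
\item[(c)] For each $\varepsilon>0$ there are $\eta\in(0,\frac12)$ and $\delta_0>0$ such that for all $\delta<\delta_0$, $x\in K$ and $a\in\mathbb B_{\sqrt\delta}(x)$ there is a holomorphic disk $\gamma:\bar{\mathbb D}\rightarrow\mathbb B_{\delta^\eta}(x)$ with $\gamma(0)=a$ and
\[
{\rm length}\,\bigl\{\zeta\in\partial\mathbb D\,:\,{\rm dist}(\gamma(\zeta),K)\ge\delta\bigr\}<2\pi\varepsilon.
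\]
\end{itemize}
\end{Th}

\subsection{}
In this part $N=1$. For $x\in K$ and $0<\delta\le s$ we set $K(x,s):=K\cap[x-s,x+s]$ and
\[
R_K(x,s,\delta):=\inf_\nu\iint\ln\frac{4s}{\max(|y-y'|,\delta)}\,d\nu(y)\,d\nu(y'),
\]
where $\nu$ runs over the probability measures on $K(x,s)$. Clearly $R_K\ge\ln2$, and $R_K-\ln s$ does not increase with $s$. Up to a bounded term, $R_K$ equals $\ln(s/{\rm cap}\,X)$, where $X$ is the real $\frac\delta2$-neighbourhood of $K(x,s)$ and cap is the logarithmic capacity, see Lemma \ref{energy}. We define
\[
W_K(x,\delta,\rho):=\int_{\sqrt\delta}^{\rho}\frac{ds}{s\,R_K(x,s,\delta)}.
\]

\begin{Th}\label{wiener}
A compact set $K\subset\mathbb R$ has the extension property if and only if
\begin{equation}\label{W}
\lim_{\eta\rightarrow0}\ \varliminf_{\delta\rightarrow0}\ \inf_{x\in K}W_K(x,\delta,\delta^\eta)=\infty.
\end{equation}
\end{Th}

A bi-Lipschitz map need not act on $C^\infty$ jets. Nevertheless, we have:

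\begin{C}\label{lip}
If two compact subsets of $\mathbb R$ are bi-Lipschitz equivalent and one of them has the extension property, then so does the other.
\end{C}

\begin{R}
This fails in $\mathbb R^2$, so in higher dimensions Theorem \ref{main} cannot be replaced by a bi-Lipschitz invariant test. Let $Z$ be the set of sums $\sum_{j\ge1}\epsilon_j16^{-j}$ with $\epsilon_j\in\{0,1\}$. It is uniformly perfect and hence admits Markov's inequality \cite{L}. So does $Z\times Z$, which therefore has the extension property \cite{Pl}. The map $(y_1,y_2)\mapsto(y_1+2y_2,0)$ is bi-Lipschitz on $Z\times Z$. For its image the function $\ln(|z_2|/\delta)/\ln(1/\delta)$ is admissible, so $\omega\ge\frac12$ and condition (b) fails.
\end{R}

For homogeneous sets the test can be evaluated explicitly.

\begin{C}\label{hset}
Suppose that $K\subset\mathbb R$ carries a measure $\mu$ such that
\[
A^{-1}h(s)\le\mu\bigl(K(x,s)\bigr)\le A\,h(s)\quad\text{for all}\quad x\in K,\ s>0,
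\]
where $A\ge1$ and $h$ is a positive nondecreasing function. Set $H(\delta,\rho):=\int_\delta^\rho h(s)\frac{ds}{s}$. Then $K$ has the extension property if and only if
\[
\lim_{\eta\rightarrow0}\ \varliminf_{\delta\rightarrow0}\ \frac{H(\delta,\delta^\eta)}{H(\delta,\sqrt\delta)}=\infty.
\]
\end{C}

\begin{E}
Let $h(s)=(\ln\frac1s)^{-\lambda}$ for small $s$, where $\lambda>0$. The quotient above equals $\int_\eta^1\tau^{-\lambda}d\tau\big/\int_{1/2}^1\tau^{-\lambda}d\tau$, so the extension property holds exactly when $\lambda\ge1$. For the symmetric Cantor set whose basic intervals have lengths satisfying $\ell_{j+1}=\ell_j^{\,b}$, $b>1$, one has $\lambda=\ln2/\ln b$. This recovers the threshold $b=2$ found in \cite{G2}.
\end{E}

\subsection{}
Let $\mathcal P_k(\mathbb C^N)$ be the space of holomorphic polynomials of degree at most $k$. The {\em Markov factors} of $K$ are
\[
M_k(K):=\sup\Bigl\{\sup_K|\nabla P|\,:\,P\in\mathcal P_k(\mathbb C^N),\ \sup_K|P|\le1\Bigr\},\qquad k\in\mathbb N.
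\]
Their polynomial growth implies the extension property \cite{Pl}. Alpan and Goncharov conjectured that some rate of growth excludes it, and asked for the boundaries of the ``zone of uncertainty'' between the two regimes \cite[Problem 4]{AG}. Our last result shows that the zone extends from polynomial growth to growth $\exp(k^{1+o(1)})$.

\begin{Th}\label{markov}
\begin{itemize}
\item[(a)] If $K\subset\mathbb R^N$ has the extension property, then for each $\varepsilon>0$ there is a constant $C$ such that $M_k(K)\le\exp(Ck^{1+\varepsilon})$ for all $k$.\smallskip
\item[(b)] Let $b_k\ge1$ satisfy $\ln b_k=O(k^{1+\varepsilon})$ for each $\varepsilon>0$. Then there is a compact set $K\subset\mathbb R$ with the extension property such that $M_k(K)\ge b_k$ for all $k$.\smallskip
\item[(c)] Let $b_k\ge1$ be nondecreasing and $\varlimsup_{k\rightarrow\infty}\frac{\ln b_k}{\ln k}=\infty$. Then there is a compact set $K\subset\mathbb R$ without the extension property such that $M_k(K)=O(k^2b_k)$.
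\end{itemize}
\end{Th}

The set in part (c) is of a familiar type, cf. \cite{T2, G1}; the new information is in (a) and (b).

\section{Proof of Theorem \ref{main}}
\subsection{Auxiliary results}
For $f\in\mathcal E(K)$, $y\in K$ and $q\in\mathbb Z_+$ we set
\[
T_y^qf(z):=\sum_{|\alpha|\le q}\frac{f^\alpha(y)}{\alpha!}(z-y)^\alpha,\quad z\in\mathbb C^N,\qquad
|f|_q:=\max_{|\alpha|\le q}\,\sup_K|f^\alpha|,
\]
\begin{equation}\label{norm}
\|f\|_q:=|f|_q+\sup\left\{\frac{|f^\alpha(y')-D^\alpha T_y^qf(y')|}{|y-y'|^{q-|\alpha|}}\,:\,y,y'\in K,\ y\ne y',\ |\alpha|\le q\right\}.
\end{equation}
By Whitney's extension theorem the seminorms $\|\cdot\|_q$ define the topology of $\mathcal E(K)$. For $q\le q'$ one has $\|f\|_q\le C\|f\|_{q'}$ with $C$ independent of $f$. Consider the inequality
\begin{equation}\label{DN}
\|f\|_q\le C\,\|f\|_p^{1-\theta}\,\|f\|_r^{\theta}\quad\text{for all}\quad f\in\mathcal E(K).
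\end{equation}

\begin{TeoA}[Tidten \cite{T1}]
The following conditions are equivalent.
\begin{itemize}
\item[(i)] $K$ has the extension property.
\item[(ii)] There are $p\in\mathbb Z_+$ and $\theta\in(0,1)$ such that for each $q$ inequality \eqref{DN} holds with some $r$ and $C$.
\item[(iii)] There is $p\in\mathbb Z_+$ such that for each $q$ and each $\theta\in(0,1)$ inequality \eqref{DN} holds with some $r$ and $C$.
\end{itemize}
\end{TeoA}

Conditions (ii) and (iii) are two standard forms of property (DN), see \cite[Sect.\,29]{MV}. The second follows from the first by iteration.

\begin{TeoB}[Ohsawa--Takegoshi \cite{OT}]
Let $\varphi$ be plurisubharmonic on a ball $B\subset\mathbb C^N$ of radius at most $1$, and let $a\in B$ satisfy $\varphi(a)>-\infty$. Then there is a holomorphic function $F$ on $B$ such that $F(a)=e^{\varphi(a)}$ and $\int_B|F|^2e^{-2\varphi}\le C_N$, where $C_N$ depends only on $N$.
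\end{TeoB}

\begin{TeoC}[Poletsky \cite{Po}]
Let $\phi$ be a bounded upper semicontinuous function on a domain $B\subset\mathbb C^N$. The value at $a\in B$ of its largest plurisubharmonic minorant is the infimum of $\frac1{2\pi}\int_0^{2\pi}\phi(\gamma(e^{it}))\,dt$ over all holomorphic disks $\gamma:\bar{\mathbb D}\rightarrow B$ with $\gamma(0)=a$.
\end{TeoC}

Apply Theorem C with $B=\mathbb B_{\delta^\eta}(x)$ and with $\phi$ the characteristic function of the relatively closed set $B\setminus K_\delta$. The plurisubharmonic minorants of $\phi$ are exactly the admissible functions. Hence conditions (b) and (c) of Theorem \ref{main} are equivalent.

\subsection{Implication (b)$\Rightarrow$(a)}
The main step is an estimate of the first derivatives.

\begin{Lm}\label{first}
Suppose that (b) holds and $\theta\in(0,1)$. There are $r\in\mathbb N$ and $A_0>1$ such that for all $A\ge A_0$ and $f\in\mathcal E(K)$ the inequalities $|f|_0\le1$ and $\|f\|_r\le A$ imply $|f|_1\le A^\theta$.
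\end{Lm}

\begin{proof}
Choose $\eta\in(0,\frac12)$ and $\delta_0\in(0,\frac14)$ such that $\omega_K(\delta,\delta^\eta)\le\frac\theta4$ for all $\delta\le\delta_0$. Fix an integer $r\ge\frac1{\eta\theta}$. Below, $c$ and $C\ge1$ are positive constants depending only on $N$ and $r$.

Assume that $A^{-\theta}\le\delta_0$, $|f|_0\le1$, $\|f\|_r\le A$ and $|f|_1>A^\theta$. We show that $A$ is bounded. Define the radius adapted to $f$ by
\[
\delta:=\min\bigl\{|f^\alpha(y)|^{-1/|\alpha|}\,:\,y\in K,\ 1\le|\alpha|\le r\bigr\},
\]
where $1/0=\infty$, and set $\rho:=\delta^\eta$. Then $0<\delta<A^{-\theta}$, and so $A\rho^r\le1$. Moreover,
\begin{equation}\label{crit}
|f^\alpha(y)|\le\delta^{-|\alpha|}\quad\text{for all}\quad y\in K,\ |\alpha|\le r,
\end{equation}
with equality for some $y=x\in K$ and some $\alpha=\beta\ne0$.

Let $P:=T_x^rf$. Clearly $|P|\le CA$ on $\mathbb B_\rho(x)$. If $z\in K_\delta\cap\mathbb B_\rho(x)$, choose $y\in K$ with $|z-y|<\delta$. Then $|y-x|<2\rho$, and \eqref{norm} and \eqref{crit} give, for $|\alpha|\le r$,
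\[
|D^\alpha P(y)|\le|f^\alpha(y)|+A(2\rho)^{r-|\alpha|}\le\delta^{-|\alpha|}+2^r\rho^{-|\alpha|}\le C\delta^{-|\alpha|}.
\]
Expanding $P$ at $y$ we get $|P(z)|\le C$. Thus \eqref{bern} yields
\[
\sup_{\mathbb B_{\sqrt\delta}(x)}|P|\le CA^{\theta/4}.
\]
On the other hand, by the Cauchy estimate for $D^\beta P(x)=f^\beta(x)$,
\[
\sup_{\mathbb B_{\sqrt\delta}(x)}|P|\ge c\,\delta^{|\beta|/2}\,|f^\beta(x)|=c\,\delta^{-|\beta|/2}\ge c\,\delta^{-1/2}>c\,A^{\theta/2}.
\]
Hence $A^{\theta/4}<C/c$, which proves the lemma.
\end{proof}

In the rest of this subsection constants do not depend on $f$. Apply the lemma to $f/\tau$ with $\tau>|f|_0$ and $A=A_0(1+\|f\|_r/\tau)$, and let $\tau\rightarrow|f|_0$. We obtain
\[
|f|_1\le C\,|f|_0^{1-\theta}\,\|f\|_r^\theta.
\]
Applied to the derivatives $(f^{\alpha+\beta})_\alpha$ of $f$ with $|\beta|<j$, this gives $|f|_j\le C|f|_{j-1}^{1-\theta}\|f\|_{r+j}^\theta$ for all $j\in\mathbb N$.

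Now fix $q\in\mathbb N$ and choose $\theta$ so that $(1-\theta)^{2q}=\frac12$. Iterating the last inequality for $j=2q,\dots,1$, we get
\begin{equation}\label{sup}
|f|_{2q}\le C\,|f|_0^{1/2}\,\|f\|_{r+2q}^{1/2}.
\end{equation}

It remains to estimate the quotients in \eqref{norm}. Let $0<\sigma\le1$. If $|y-y'|>\sigma$, estimating the numerator term by term shows that the quotient is at most $C\sigma^{-q}|f|_q$. If $|y-y'|\le\sigma$, we write $T_y^qf=T_y^{2q}f-(T_y^{2q}f-T_y^qf)$ and find that it is at most $\sigma^q\|f\|_{2q}+C|f|_{2q}$. Therefore
\[
\|f\|_q\le C\bigl(\sigma^{-q}|f|_{2q}+\sigma^q\|f\|_{2q}\bigr).
\]
Take $\sigma^{2q}=|f|_{2q}/\|f\|_{2q}$, or let $\sigma\rightarrow0$ if $|f|_{2q}=0$. Together with \eqref{sup} this gives
\[
\|f\|_q\le C\,|f|_{2q}^{1/2}\,\|f\|_{2q}^{1/2}\le C\,\|f\|_0^{1/4}\,\|f\|_{r+2q}^{3/4}.
\]
Thus condition (ii) of Theorem A holds with $p=0$ and exponent $\frac34$, and $K$ has the extension property.

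\subsection{Implication (a)$\Rightarrow$(b)}
Let $K$ have the extension property, and let $p$ be as in Theorem A\,(iii). Assume, on the contrary, that (b) fails. Since $\omega_K$ is monotone in $\rho$, there is $\kappa>0$ such that for every $\eta\in(0,\frac12)$ the inequality $\omega_K(\delta,\delta^\eta)>\kappa$ holds for some arbitrarily small $\delta$.

We choose parameters in the following order. First, we set
\[
\lambda:=\frac{N+p+2}{\kappa},\qquad q:=\lceil4(N+\lambda)\rceil,\qquad\theta:=\frac1{N+\lambda+1}.
\]
Next, we take $r\ge4$ for which \eqref{DN} holds with these $p,q,\theta$. Finally, we set $\eta:=\frac1r$. Below, the constants $C$ may depend on these parameters and on $K$, but not on $\delta$ or on the objects chosen together with $\delta$.

Take a sufficiently small $\delta$ with $\omega_K(\delta,\rho)>\kappa$, where $\rho:=\delta^\eta\ge\delta^{1/4}$. There are points $x\in K$, $a\in\mathbb B_{\sqrt\delta}(x)$ and an admissible function $u$ on $\mathbb B_\rho(x)$ with $u(a)>\kappa$. Apply Theorem B to $\varphi:=\lambda u\ln\frac1\delta$. The resulting function $F$ satisfies
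\begin{equation}\label{large}
F(a)\ge\delta^{-\lambda\kappa}=\delta^{-N-p-2}.
\end{equation}
The submean inequality for $|F|^2$ on balls of radius $\frac\delta2$ gives
\begin{equation}\label{Fb}
|F|\le C\delta^{-N-\lambda}\ \ \text{on}\ \ \mathbb B_{3\rho/4}(x),\qquad
|F|\le C\delta^{-N}\ \ \text{on}\ \ K_{\delta/2}\cap\mathbb B_{3\rho/4}(x).
\end{equation}

Let $\chi\in C^\infty(\mathbb R^N)$ be equal to $1$ near $x$, vanish for $|y-x|\ge\frac\rho2$ and satisfy $|D^\alpha\chi|\le C_\alpha\rho^{-|\alpha|}$. Let $f\in\mathcal E(K)$ be the jet of the function $G:=\chi F|_{\mathbb R^N}$, extended by zero. By \eqref{Fb}, the Cauchy estimates and the Leibniz rule, for $|\alpha|\le\max(p,r)$,
\begin{equation}\label{Gb}
|D^\alpha G|\le C\delta^{-N-\lambda}\rho^{-|\alpha|}\ \ \text{on}\ \ \mathbb R^N,\qquad
|D^\alpha G|\le C\delta^{-N-|\alpha|}\ \ \text{on}\ \ K_{\delta/4}\cap\mathbb R^N.
\end{equation}
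Since $\rho^r=\delta$, the first estimate and Taylor's formula imply
\[
\|f\|_r\le C\delta^{-N-\lambda-1}=C\delta^{-1/\theta}.
\]
The second estimate implies $\|f\|_p\le C\delta^{-N-p}$. Indeed, if $y,y'\in K$ and $|y-y'|<\frac\delta4$, then the segment $[y,y']$ lies in $K_{\delta/4}$ and Taylor's formula applies. If $|y-y'|\ge\frac\delta4$, then the quotient in \eqref{norm} is bounded by a sum of terms of size $C\delta^{-N-|\beta|}|y-y'|^{|\beta|-p}\le C\delta^{-N-p}$ with $|\beta|\le p$.

Now \eqref{DN} yields
\begin{equation}\label{fq}
|f|_q\le\|f\|_q\le C\delta^{-N-p-1}.
\end{equation}
The polynomial $T_x^qf$ is the Taylor polynomial of $F$ at $x$, and $|a-x|<\delta^{1/4}\rho$. By the first inequality in \eqref{Fb} and the Cauchy estimates on a complex line through $x$ and $a$,
\[
|F(a)-T_x^qf(a)|\le C\delta^{-N-\lambda}\,\delta^{(q+1)/4}\le C.
\]
Together with \eqref{fq} this gives $|F(a)|\le C\delta^{-N-p-1}$. For small $\delta$ this contradicts \eqref{large}.

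The proof of the theorem is complete.\qed

\section{Proof of Theorem \ref{wiener}}
In this section $K\subset\mathbb R$, and $c,C$ are positive absolute constants. For basic facts of potential theory in the plane, see, e.g., \cite{Ra}. We fix $x\in K$ and $\delta$, and write $R(s):=R_K(x,s,\delta)$.

\begin{Lm}\label{energy}
Let $0<\delta\le s$.
\begin{itemize}
\item[(a)] The set $X:=K(x,s)+[-\frac\delta2,\frac\delta2]$ satisfies $\ln(s/{\rm cap}\,X)\le R(s)+C$.
\item[(b)] Each probability measure $\nu$ on $K(x,s)+[-\delta,\delta]$ satisfies
\[
\iint\ln\frac{12s}{|t-t'|}\,d\nu(t)\,d\nu(t')\ge R(s).
\]
\end{itemize}
\end{Lm}

\begin{proof}
(a) For $d\in\mathbb R$, the mean of $-\ln|d+\xi-\xi'|$ over $\xi,\xi'\in[-\frac\delta2,\frac\delta2]$ is at most $-\ln\max(|d|,\delta)+C$. Indeed, if $|d|\ge2\delta$, then $|d+\xi-\xi'|\ge|d|/2$. If $|d|<2\delta$, we use that the mean of $-\ln|\cdot|$ over any interval of length $\delta$ is at most $1+\ln\frac2\delta$.

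Now convolve a probability measure on $K(x,s)$ with the uniform distribution on $[-\frac\delta2,\frac\delta2]$. The result is a probability measure on $X$, so its logarithmic energy is at least $-\ln{\rm cap}\,X$. This proves (a).

(b) Let $\pi(t)$ be the leftmost point of $K(x,s)$ nearest to $t$. On the support of $\nu$ we have $|t-t'|\le3\max(|\pi(t)-\pi(t')|,\delta)$. It remains to use $\pi_*\nu$ in the definition of $R(s)$.
\end{proof}

\begin{Proposition}\label{two}
Let $0<\delta\le\frac14$, $\sqrt\delta<\rho\le1$ and $W:=W_K(x,\delta,\rho)$. Then
\[
c\,e^{-CW}-\frac1{\ln(\rho/\delta)}\ \le\ \omega_K(x,\delta,\rho)\ \le\ C\,e^{-cW}.
\]
\end{Proposition}

The upper bound is the classical Wiener type estimate, cf. \cite{Ma}; we include its proof for completeness. The lower bound uses the fact that $K$ lies on a line.

\begin{proof}
We may assume that $x=0$, and we write $\mathbb D_s:=\mathbb B_s(0)$.\smallskip

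{\em Upper bound.} Let $u$ be admissible. Replacing $u$ by $\max(u,0)$, we assume that $u\ge0$, and we set $S(s):=\sup_{\mathbb D_s}u$.

Let $\sqrt\delta\le s\le\frac\rho8$, and let $\nu$ be the equilibrium measure of the set $X$ of Lemma \ref{energy}\,(a). Note that $X\subset K_\delta\cap[-\frac32s,\frac32s]$. We define
\[
U(z):=\int\ln\frac{6s}{|z-t|}\,d\nu(t),\qquad L:=\ln\frac{6s}{{\rm cap}\,X}.
\]
Then $\ln8\le L\le CR(s)$, and $U\le L$ on $\mathbb C$ by Frostman's theorem. Also, $U<0$ on $\partial\mathbb D_{8s}$ and $U\ge\ln2$ on $\mathbb D_s$. The function $U$ is harmonic off $X$, and $u=0$ on $X$. By the maximum principle in $\mathbb D_{8s}\setminus X$, we have $u\le S(8s)(1-U/L)$ on $\mathbb D_{8s}$. Therefore
\[
S(s)\le S(8s)\,e^{-c/R(s)}.
\]
Iterating this inequality, we obtain for each $s_0\in[\sqrt\delta,8\sqrt\delta)$
\[
S(\sqrt\delta)\le\exp\Bigl(-c\sum_{j\ge0\,:\ 8^js_0\le\rho/8}\frac1{R(8^js_0)}\Bigr).
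\]
Since $R\ge\ln2$, the mean of this sum with respect to $ds_0/s_0$ is at least $(W-3)/\ln8$. A suitable choice of $s_0$ gives the upper bound.\smallskip

{\em Lower bound.} The set $Y:=K(0,2\rho)+[-\delta,\delta]$ is a finite union of nondegenerate segments. Let $\mu$ be its equilibrium measure and $g$ its Green function with pole at infinity. Then $g$ is continuous, nonnegative and subharmonic on $\mathbb C$, and it vanishes exactly on $Y$. Since $0\in Y$,
\[
g(z)=\int\ln\Bigl|1-\frac zt\Bigr|\,d\mu(t).
\]
We now write $S(s):=\max_{|z|\le s}g(z)$, and we denote by $m(s)$ the mean of $g$ over $\partial\mathbb D_s$. By Jensen's formula,
\begin{equation}\label{jensen}
m(s)=\int_0^s\mu([-\sigma,\sigma])\,\frac{d\sigma}\sigma.
\end{equation}

First, we prove a doubling inequality for $g$. For $|z|\le s$,
\[
g(z)\le g(z)+g(-z)=\int\ln\Bigl|1-\frac{z^2}{t^2}\Bigr|\,d\mu(t)\le\int\ln\Bigl(1+\frac{s^2}{t^2}\Bigr)d\mu(t)=2g(is).
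\]
Since $\ln(1+\lambda^2v)\le\lambda^2\ln(1+v)$ for $\lambda\ge1$ and $v\ge0$, it follows that $S(\lambda s)\le2\lambda^2S(s)$. The Poisson majorization gives $0<S(s/2)\le3m(s)$. Hence
\begin{equation}\label{doubling}
S(\lambda s)\le24\lambda^2m(s)\quad\text{for all}\quad s>0,\ \lambda\ge1.
\end{equation}

Next, let $\sqrt\delta\le s\le\rho$. Let $\mu_s$ be the restriction of $\mu$ to $[-\frac s2,\frac s2]$, and let $n(s)$ be its mass. Since $\delta\le\frac s2$, the measure $\mu_s$ is supported in $K(0,s)+[-\delta,\delta]$. For $t$ in its support we have $g(t)=0$, so Jensen's formula for the circle $|z-t|=12s$ gives
\[
\int\ln\frac{12s}{|t-t'|}\,d\mu_s(t')\le S(13s).
\]
Integrating against $\mu_s$ and using Lemma \ref{energy}\,(b), we get $n(s)^2R(s)\le n(s)S(13s)$. By \eqref{doubling}, $n(s)\le Cm(s/2)/R(s)$. By \eqref{jensen}, this means that
\[
\frac d{ds}\ln m(s/2)\le\frac C{s\,R(s)}
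\]
for almost all such $s$. Integrating and applying \eqref{doubling} once more, we obtain
\begin{equation}\label{decay}
m(\sqrt\delta/2)\ge e^{-CW}m(\rho/2)\ge c\,e^{-CW}S(3\rho).
\end{equation}

Finally, set $v:=g/S(3\rho)$, so that $v\le1$ on $\bar{\mathbb D}_{3\rho}$. Let $z\in K_\delta\cap\mathbb D_\rho$, and choose $y\in K$ with $|z-y|<\delta$. Then $|y|<2\rho$, so $J:=[y-\delta,y+\delta]\subset Y$. The Green function $g_J$ is at least $\ln(\rho/\delta)$ on $\partial\mathbb B_\rho(y)$ and at most $\ln(1+\sqrt2)<1$ on $\mathbb B_\delta(y)$. By the maximum principle in $\mathbb B_\rho(y)\setminus J$,
\[
v(z)\le\frac{g_J(z)}{\ln(\rho/\delta)}\le\frac1{\ln(\rho/\delta)}.
\]
Thus $v-1/\ln(\rho/\delta)$ is admissible, and \eqref{decay} gives the lower bound.
\end{proof}

For $\rho=\delta^\eta$ the term $1/\ln(\rho/\delta)$ tends to $0$ as $\delta\rightarrow0$. Hence Proposition \ref{two} shows that \eqref{W} is equivalent to condition (b) of Theorem \ref{main}.

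The proof of the theorem is complete.\qed

\section{Proofs of Corollaries \ref{lip} and \ref{hset}}
\begin{proof}[{\bf 4.1. Proof of Corollary \ref{lip}}]
Let $\Phi:K\rightarrow K'$ be a bijection such that $\Phi$ and $\Phi^{-1}$ are $L$-Lipschitz, $L\ge1$. Then $\Phi(K(x,s))\subset K'(\Phi(x),Ls)$ and
\[
\max(|\Phi(y)-\Phi(y')|,\delta)\ge L^{-1}\max(|y-y'|,\delta).
\]
Pushing measures forward by $\Phi$ and using $R_K\ge\ln2$, we get
\[
R_{K'}(\Phi(x),Ls,\delta)\le R_K(x,s,\delta)+2\ln L\le(1+2\log_2L)\,R_K(x,s,\delta).
\]
Therefore
\[
W_{K'}(\Phi(x),\delta,\rho)\ge\frac{W_K(x,\delta,\rho)-\log_2L}{1+2\log_2L},
\]
and condition \eqref{W} passes from $K$ to $K'$.
\end{proof}

\begin{proof}[{\bf 4.2. Proof of Corollary \ref{hset}}]
Here the constants depend only on $A$. The set $K(x,2s)$ is covered by at most four sets $K(y,s)$ with $y\in K$, so $h(2s)\le4A^2h(s)$. For a probability measure $\nu$ on $K(x,s)$, the double integral in the definition of $R_K$ equals
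\[
\int_\delta^{4s}(\nu\times\nu)\{|y-y'|\le\sigma\}\,\frac{d\sigma}\sigma.
\]
If $\nu$ is the normalized restriction of $\mu$, then $(\nu\times\nu)\{|y-y'|\le\sigma\}\le A^2h(\sigma)/h(s)$.

Conversely, for $\sigma\le4s$ take a maximal set of points $y_1,\dots,y_n\in K(x,s)$ with mutual distances greater than $\frac\sigma2$. The sets $K(y_i,\frac\sigma4)$ are disjoint and lie in $K(x,2s)$, so $n\le Ch(s)/h(\sigma)$. By maximality, $K(x,s)$ splits into $n$ Borel sets of diameter at most $\sigma$. By the Cauchy--Schwarz inequality, every $\nu$ then satisfies
\[
(\nu\times\nu)\{|y-y'|\le\sigma\}\ge\frac1n\ge c\,\frac{h(\sigma)}{h(s)}.
\]

Thus $R_K(x,s,\delta)$ is comparable to $H(\delta,4s)/h(s)$. For $s\ge2\delta$ we may replace $H(\delta,4s)$ by $H(\delta,s)$, because $H(s,4s)\le CH(\frac s2,s)$. Consequently, uniformly in $x$, the integral $W_K(x,\delta,\rho)$ is comparable to
\[
\int_{\sqrt\delta}^\rho\frac{h(s)\,ds}{s\,H(\delta,s)}=\ln\frac{H(\delta,\rho)}{H(\delta,\sqrt\delta)}.
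\]
It remains to apply Theorem \ref{wiener}.
\end{proof}

\section{Proof of Theorem \ref{markov}}
(a) Fix $\varepsilon\in(0,1)$. By Theorem \ref{main} and the monotonicity of $\omega_K$ in $\rho$, there is $t_0\ge2$ such that $\omega_K(e^{-t},1)\le1-2^{-\varepsilon}$ for all $t\ge t_0$. For a nonzero $P\in\mathcal P_k(\mathbb C^N)$ we set
\[
\Delta(t):=\ln\sup_{K_1}|P|-\ln\sup_{K_{e^{-t}}}|P|,\qquad t\ge0.
\]
The classical Bernstein inequality for concentric balls gives $\Delta(t)\le kt$. For $t\ge t_0$, inequality \eqref{bern} with $\delta=e^{-t}$ and $\rho=1$, applied at all $x\in K$, gives
\[
\Delta(t)-\Delta(t/2)\le(1-2^{-\varepsilon})\Delta(t),\quad\text{i.e.}\quad\Delta(t)\le2^\varepsilon\Delta(t/2).
\]
Halving $t$ until it drops below $t_0$, we obtain $\Delta(t)\le2t_0k\,t^\varepsilon$ for all $t\ge1$.

Take $t:=(4t_0k)^{1/(1-\varepsilon)}\ge8$ and $\delta:=e^{-t}$. Then $\Delta(t)\le\frac t2$. By the Schwarz lemma, for $x\in K$ and $z\in\mathbb B_\delta(x)$,
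\[
|P(z)-P(x)|\le2\delta\sup_{K_1}|P|\le2\sqrt\delta\,\sup_{K_\delta}|P|\le\frac12\sup_{K_\delta}|P|.
\]
Hence $\sup_{K_\delta}|P|\le2\sup_K|P|$, and the Cauchy estimate yields $M_k(K)\le2e^t$. Since $\varepsilon$ is arbitrary, this proves (a).\smallskip

(b) Set $\beta_j:=2+2^{-j}\bigl(1+\max_{k<2^{j+1}}\ln b_k\bigr)$ for $j\in\mathbb Z_+$. By the hypothesis, $\ln\beta_j=o(j)$. Define $B_j$ by
\[
\ln B_j:=\inf_{\varepsilon>0}\,\sup_{i\ge0}\bigl(\ln\beta_i+\varepsilon(j-i)\bigr).
\]
This sequence is concave, nondecreasing and $o(j)$. Thus $B_j\ge\beta_j\ge2$ and $B_{j+1}/B_j\rightarrow1$.

Let $\ell_j:=\exp(-2^jB_j)$, so that $\ell_{j+1}\le\ell_j^2<\ell_j/2$. Let $K\subset[0,\ell_0]$ be the symmetric Cantor set with $2^j$ basic intervals of length $\ell_j$ at level $j$. The measure giving mass $2^{-j}$ to each of them satisfies the hypothesis of Corollary \ref{hset} with $A=3$, where $h=2^{-j}$ on $(\ell_{j+1},\ell_j]$ and $h=1$ on $(\ell_0,\infty)$. Moreover,
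\[
H(\ell_{j+1},\ell_j)=2B_{j+1}-B_j=(1+o(1))B_j.
\]
Fix $n\in\mathbb N$ and set $\eta:=2^{-n-2}$. If $\ell_{j+1}<\delta\le\ell_j$ and $j$ is large, then $\sqrt\delta\le\ell_{j-1}$ and $\delta^\eta\ge\ell_{j-n}$. Hence
\[
\frac{H(\delta,\delta^\eta)}{H(\delta,\sqrt\delta)}\ge\frac{H(\ell_j,\ell_{j-n})}{H(\ell_{j+1},\ell_{j-1})}\longrightarrow\frac n2\quad\text{as}\quad j\rightarrow\infty.
\]
By Corollary \ref{hset}, $K$ has the extension property.

Now let $2^j\le k<2^{j+1}$, and let $P$ be the monic polynomial of degree $2^j$ vanishing at the left endpoints of the basic intervals of level $j$. A point where $|P|$ attains its maximum on $K$ lies within $\ell_j$ of one of these zeros. Taylor's formula at this zero gives
\[
\sup_K|P|\le\bigl(e^{M_k(K)\ell_j}-1\bigr)\sup_K|P|.
\]
Therefore $M_k(K)\ge\ell_j^{-1}\ln2\ge(e\ln2)\,b_k\ge b_k$.\smallskip

(c) Choose integers $k_j\ge2$ such that $k_{j+1}\ge2k_j$ and $b_{k_j}\ge k_j^{\,j+3}$, $j\in\mathbb N$. We set
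\[
a_j:=k_j^{-2},\qquad\delta_j:=k_j^{-j-3},\qquad J_j:=[a_j,a_j+\delta_j],\qquad K:=[-1,0]\cup\bigcup_{j\ge1}J_j.
\]
The distance from $J_j$ to $K\setminus J_j$ is at least $a_j/2$. For fixed $\eta$ and large $j$ we have $\delta_j^\eta<a_j/2$. Hence $K(a_j,s)\subset J_j$ and $R_K(a_j,s,\delta_j)=\ln(4s/\delta_j)$ for $\delta_j\le s\le\delta_j^\eta$. It follows that
\[
W_K(a_j,\delta_j,\delta_j^\eta)\le\int_{\sqrt{\delta_j}}^1\frac{ds}{s\ln(s/\delta_j)}=\ln2.
\]
By Theorem \ref{wiener}, $K$ does not have the extension property.

Let $P\in\mathcal P_k(\mathbb C)$ satisfy $\sup_K|P|\le1$. By the classical Markov inequality, $|P^{(n)}|\le(2k^2)^n$ on $[-1,0]$ for all $n$. If $k<k_j$, then $J_j\subset[0,2k^{-2}]$, and Taylor's formula at $0$ gives $|P'|\le2e^4k^2$ on $J_j$. If $k\ge k_j$, then Markov's inequality on $J_j$ gives $|P'|\le2k^2/\delta_j\le2k^2b_k$ there. Thus $M_k(K)\le2e^4k^2b_k$.

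The proof of the theorem is complete.\qed

\end{document}
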